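\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\HH{{\mathbb H}}
\def\E{{\mathbb E}}
\def\W{{\mathbb W}}
\def\CL{{\mathcal L}}
\def\fsp{{\mathfrak{sp}}}
\def\Ind{\operatorname{Ind}}
\def\ad{\operatorname{ad}}
\def\ch{\operatorname{ch}}
\def\Dirac{\partial\!\!\!/}
\def\eps{\varepsilon}

\begin{document}

\title[Scharlemann manifolds and Lipschitz 4-manifolds]{Scharlemann manifolds and Rokhlin's theorem for Lipschitz 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the signature of a closed Lipschitz spin $4$-manifold is divisible by $16$. As a corollary, the fake self-equivalences of $S^1\times S^3\,\#\,(S^2\times S^2)$ given by Scharlemann manifolds are not realized by bi-Lipschitz maps. Both existence and uniqueness of Lipschitz structures fail in dimension four even after stabilization.
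\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

Let $K\subset S^3$ be a knot, and $\Sigma_K$ be the homology sphere given by $\pm1$ surgery on $K$. Surgering a meridian of $K$ in $S^1\times\Sigma_K$, with the spin framing, produces the {\it Scharlemann manifold} $M(K)$. Collapsing the exterior of this loop in $\Sigma_K$ to a solid torus gives a homotopy equivalence
$$h_K: M(K)\longrightarrow M_0=S^1\times S^3\,\#\,(S^2\times S^2).$$
Scharlemann \cite{s} deduced from Rokhlin's theorem \cite{r} that, for the trefoil, $h_K$ is not homotopic to a diffeomorphism. Akbulut \cite{a1}, \cite{a2} and Tange \cite{t} proved that $M(K)$ is nevertheless diffeomorphic to $M_0$. So the fake object is the map. By \cite{fq} its action on $\pi_1$ and $\pi_2$ is realized by a homeomorphism. To ask how regular this homeomorphism can be is to ask how much smoothness Rokhlin's theorem needs.

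A {\it Lipschitz manifold} is a manifold with an atlas whose transition maps are locally bi-Lipschitz. Sullivan \cite{su1} showed that outside dimension four every topological manifold has an essentially unique Lipschitz structure. In those dimensions Lipschitz structures therefore do not see the Kirby--Siebenmann invariant. Donaldson and Sullivan \cite{ds} showed that existence and uniqueness fail in dimension four. Their obstructions come from Donaldson's theorems, and disappear after adding enough copies of $S^2\times S^2$. To my knowledge it has remained open whether Rokhlin's theorem holds for Lipschitz manifolds. Its usual proofs need transversality or a Dirac operator, and neither is available (cf.\ \cite{su2}). Here we show that it does hold.

\begin{Thm}\label{main}
If $X$ is a closed oriented Lipschitz $4$-manifold with $w_2(X)=0$, then $\sigma(X)\equiv 0 \pmod{16}$.
\end{Thm}

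\begin{Cor}\label{cor}
Let $H$ be a connected sum of any number of copies of $S^2\times S^2$, possibly none.
\begin{itemize}
\item[(a)] A closed spin topological $4$-manifold with nonzero Kirby--Siebenmann invariant, such as $|E_8|\,\#\,H$, has no Lipschitz structure.
\item[(b)] If $K$ has Arf invariant one, no bi-Lipschitz homeomorphism $M(K)\#H\to M_0\#H$ induces the same maps on $\pi_1$ and $\pi_2$ as $h_K\#\mathrm{id}$.
\item[(c)] The homeomorphic smooth manifolds $S^1\tilde\times S^3\,\#\,K3\,\#\,H$ and $S^1\tilde\times S^3\,\#\,11(S^2\times S^2)\,\#\,H$ (cf.\ \cite{k}) are not bi-Lipschitz homeomorphic.
\end{itemize}
\end{Cor}

The proof starts from the fact that instanton moduli spaces are smooth even when $X$ is not. The $Sp(1)$ instantons of charge one and of a fixed small size form a closed smooth spin $4$-manifold $V$, and their centers define a map $V\to X$ of some degree $d$. The index theorem gives
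\begin{equation}\label{key}
3\sigma(V)+2N=3d\,\sigma(X),
\end{equation}
where $N$ counts the instantons in $V$ that deform to first order into irreducible $Sp(2)$ instantons. For smooth $X$ one expects $V=X$ from the collar theorem, but no collar theorem is known for Lipschitz manifolds. We replace it by two cobordisms. Donaldson's cobordism \cite{d}, read backwards on $X\#\overline{\C P}{}^2$, gives $d=\pm1$. The moduli space of $Sp(2)$ instantons gives $N=0$, and this is the main new step. Rokhlin's theorem for $V$ then finishes the proof.

The analytic foundations are those of \cite{ds}. Enlarging the equation to absorb $H^+$ follows Taubes \cite{ta}. Obtaining a relation from the reducibles of a larger moduli space is the idea of Pidstrigach and Tyurin \cite{pt}, and we blow up these reducibles as Kronheimer and Mrowka do \cite{km}. We do not treat quasiconformal manifolds, or the Kirby--Siebenmann invariant of nonspin manifolds.

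\section{A review of instantons on Lipschitz manifolds}

Let $M$ be a closed connected oriented Lipschitz $4$-manifold, with a measurable metric that is uniformly comparable to the Euclidean metric in charts. Put $\ell=b^+-b_1$, so that $1+\ell=(\chi+\sigma)/2$. For $p>2$ close to $2$ we use the spaces of bundle valued forms
$$\Omega^0=W^{1,2p}\subset C^0,\quad \Omega^1=\{a\in L^{2p}: da\in L^p\},\quad \Omega^+=L^p(\Lambda^+).$$
Connections are of class $\Omega^1$, and gauge transformations are of class $\Omega^0$. An $Sp(n)$ bundle $E$ is regarded as a quaternionic vector bundle. Its {\it charge} is $k=c_2(E)[M]$, and we normalize the $L^2$ norm so that $\|F_A^-\|^2-\|F_A^+\|^2=k$. We call $\|F_A\|^2$ the energy. The following facts are the Lipschitz case of the theory in \cite{ds}; for the index see also \cite{te}.

\begin{itemize}
\item[(F1)] For such a metric on $\R^4$, and the Euclidean $d^*$, the operator $(d^*,d^+):\dot W^{1,q}\to L^q$ is invertible for $2\le q\le p$. (In Euclidean terms $d^+$ is $d^{+}_0+m\,d^{-}_0$ with $\sup|m|<1$, and the singular integral taking $d_0^+a$ to $d_0^-a$ is an isometry of $L^2$.)
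\item[(F2)] The de Rham theorem holds, and $d:\Omega^1\to L^p$ has closed range. There are operators $Q:\Omega^1\to\Omega^0$ with $Qd_A-1$ compact. For any of them, $D_A=(Q,d_A^+):\Omega^1\to\Omega^0\oplus\Omega^+$ is Fredholm. Its index is $-(1+\ell)$ on the trivial real line bundle, and $8k-3(1+\ell)$ on the adjoint bundle of an $Sp(1)$ bundle.
\item[(F3)] The gauge group acts smoothly and properly on connections, with slices.
\end{itemize}

We also use two theorems of Uhlenbeck. On a ball, a connection of small energy has a gauge with $d^*A=0$ and $\|A\|_{W^{1,q}}\le C\|F_A\|_{L^q}$ for $q=2,p$ (\cite{u1}; it extends to $\Omega^1$ by mollifying). A connection of finite energy on a punctured ball has such a gauge, for $q=2$, on a smaller unpunctured ball \cite{u2}. In these gauges $\|A\|_{L^4}$ is small, so the operator in (F1) stays invertible when we add the term $a\mapsto(A\wedge a)^+$. Apply this to a cutoff of $A$. We find that if $F_A^+\in L^p$, then on a smaller ball $A\in W^{1,p}$ and
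\begin{equation}\label{reg}
\|A\|_{W^{1,p}}\le C(\|F_A\|_{L^2}+\|F_A^+\|_{L^p}).
\end{equation}

Our Banach spaces have $C^1$ bump functions. Hence a Fredholm section with compact zero set reduces to a section of a finite rank bundle over a finite dimensional $C^1$ manifold, which can be smoothed and made transverse. We call the result a {\it perturbation} of the zero set. It is a compact smooth manifold, as close as we like to the original zero set, and its stable tangent bundle is the index bundle. A perturbation chosen on a boundary extends to the interior.

Let $P$ be a finite complex, and $\W\to P\times M$ be a real vector bundle. Any family of connections on $\W$ defines the index $\Ind\W\in KO(P)$ of the operators $D_A$. It depends only on the topological type of $\W$, since the choices of $A$ and $Q$ are convex and continuous bundle isomorphisms can be approximated by Lipschitz ones. It can be computed on a smooth manifold.

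\begin{Lem}\label{index}
Let $\pi:M\to Y$ and $f:Y'\to Y$ be degree one maps of closed connected oriented $4$-manifolds, where $Y'$ is smooth with a spin$^c$ Dirac operator $\Dirac^-$. There is an integer $j$ such that for every real bundle $\W\to P\times Y$,
$$\Ind(\pi^*\W)=(\operatorname{ind}\Dirac^-_{f^*\W})_{\R}+j\,\W|_{P\times pt}\quad\text{in } KO(P).$$
If $Y'$ is spin, the first term on the right is quaternionic, and
\begin{equation}\label{ch}
\ch\big(\Ind(\pi^*\W)_\C\big)=-2\ch(\W_\C)/[Y]-(1+\ell)\ch(\W_\C)/[pt].
\end{equation}
\end{Lem}

\proof Each of the three terms is a homomorphism $T:KO(P\times Y)\to KO(P)$ that is natural in $P$ and $KO(P)$-linear. Any such $T$ is the slant product with a class in $KO_0(Y)$ (cf.\ \cite{at}). To see this, let $Y^*$ be a Spanier--Whitehead dual of $Y_+$, and let $\omega$ be the pullback of the Bott class by the duality map $Y^*\wedge Y_+\to S^{8i}$. After multiplication by a Bott class, every element of $KO(P\times Y)$ is the pullback of a product $\alpha\times\omega$ by a map $S^{8i'}\wedge P_+\to P'\wedge Y^*$, with $P'$ finite and $\alpha\in\widetilde{KO}(P')$. So $T$ is determined by $T(\omega)\in\widetilde{KO}(Y^*)=KO_0(Y)$.

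The coefficient groups $KO_{-1}$, $KO_{-2}$, $KO_{-3}$ vanish, so the Atiyah--Hirzebruch spectral sequence gives $KO_0(Y)\cong\Z^2$. A class is therefore determined by its values on the trivial line bundle and on the adjoint bundle of charge one. Choose $j$ so that the two sides agree on the trivial line bundle. On both sides the second value is $8$ plus three times the first, so they agree. The families index theorem \cite{as} on $Y'$ now gives (\ref{ch}), with the last coefficient read off from the trivial bundle. \qed

\vspace{.05in}

Take $\pi=\mathrm{id}$ and $P=S^1$. Since complex bundles and adjoint bundles are orientable, the determinant line of $D_A$ on $\ad E$ has a gauge invariant orientation over the connected space of all connections on $E$. We orient all moduli spaces in this way.

\section{Small instantons}

From now on $X$ is as in Theorem \ref{main}, and we may assume it is connected. Choose a metric that is Euclidean on a coordinate ball $B_6$ of radius $6$ about a point $x_0$. Fix a smooth metric on $\R^4\#\overline{\C P}{}^2$ that is Euclidean outside the unit ball. Scale it by $r\in(0,1)$ and insert it in place of $B_r$. This gives $X_r=X\#\overline{\C P}{}^2$, and we put $X_0=X$. Let $e$ be the exceptional sphere, and $\hat B_t$ be the part of $X_r$ that replaces $B_t$. Let $\pi:X_r\to X$ be the collapsing map, equal to the identity outside $\hat B_r$.

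We study $Sp(n)$ connections on $X_r$, for $n=1,2$, that are nearly trivial away from one point. To remove the effect of $H^1$ and $H^+$ we need an almost parallel frame for such connections.

Cover $X^\circ=X-B_4$ by finitely many coordinate balls $U_\alpha$, whose union is connected and misses $B_3$. Take Lipschitz functions $\rho_\alpha$ supported in $U_\alpha$ with sum $1$ on $X^\circ$. For a collection of sections $s_\alpha$ of $E|_{U_\alpha}$ put
$$q_A(s)=\sum_\alpha\int_{U_\alpha}|d_As_\alpha|^2+\sum_{\alpha,\beta}\int_{U_\alpha\cap U_\beta}|s_\alpha-s_\beta|^2 .$$
The first sum uses the Euclidean metric of each ball. We consider the eigenvalues of $q_A$ relative to the $L^2$ norm on $\bigsqcup U_\alpha$, with total volume normalized to $1$, and count them with quaternionic multiplicity. Let $\kappa(A)$ be the $n$-th eigenvalue.

There is an $\eta_0>0$, independent of $A$, such that at most $n$ eigenvalues lie below $\eta_0$. Indeed, for orthonormal collections with small $q_A$, the Poincar\'e inequality shows that the pointwise Gram matrix is $L^1$-close to the identity, so it is invertible somewhere.

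If $\kappa(A)<\eta_0$, let $E_\infty\cong\HH^n$ be the span of the first $n$ eigenvectors. The operator of $q_A$ is the Euclidean Neumann Laplacian plus a relatively compact term that is polynomial in $A$. So $E_\infty\subset W^{1,2p}$ depends smoothly on $A$. For $x\in X^\circ$ define maps $E_\infty\to E_x$ by
$$S_x(s)=\sum\rho_\alpha(x)s_\alpha(x),\qquad u_x=S_x\,\varphi(S_x^*S_x),$$
where $\varphi$ is smooth and compactly supported, with $\varphi(t)=t^{-1/2}$ near $1$. We call $u$ the {\it frame} of $A$. It is gauge equivariant, uniformly bounded, and smooth in $A$. It is unitary wherever $S$ is nearly so, and it is parallel when $A$ is trivial. If $A$ is a sum of two $Sp(1)$ connections, each summand has exactly one small eigenvalue, and $u$ is the sum of their frames.

Choose bounded closed forms supported in $X-B_5$: $3$-forms $\beta_j$ giving a basis of $H^3(X;\R)$, and $2$-forms $\gamma_i$ giving a basis of a maximal positive subspace of $H^2(X;\R)$. Our equations, for a connection $A$ and $\xi=(\xi_i)\in\fsp(E_\infty)^{b^+}$, are
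\begin{equation}\label{eq}
F_A^+=\sum_i\gamma_i^+\otimes u\,\xi_i\,u^*,\qquad \int (u^*d_Au)_{\rm skew}\wedge\beta_j=0 .
\end{equation}
By a {\it solution} we mean a solution with $\kappa(A)\le\eta$ and $|\xi|\le\eta$, for a small constant $\eta<\eta_0$. Thus $\|F_A^+\|_{L^\infty}\le C\eta$. The terms involving $u$ contribute compact operators to the linearization. So (\ref{eq}) is Fredholm modulo gauge, with index class
\begin{equation}\label{tangent}
\Ind(\ad E)+\ell\,\fsp(E_\infty).
\end{equation}
For $n=1$ its rank is $8k-3$.

\begin{Lem}\label{zero}
If $\eta$ is small then, for all $r\in[0,1)$, the only solution of charge zero is the trivial connection with $\xi=0$. The linearization of {\rm(\ref{eq})} there is an isomorphism on a slice.
\end{Lem}

\proof Put $\gamma=\sum\gamma_i\otimes\xi_i$. By the choice of the $\gamma_i$, the norm $\|\gamma^+\|$ is comparable to $|\xi|$, and $\|\gamma^-\|\le\theta\|\gamma^+\|$ for a constant $\theta<1$. So a form $F$ with $F^+=\gamma^+$ satisfies
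\begin{equation}\label{pos}
\int\langle F\wedge\gamma\rangle\ \ge\ \|\gamma^+\|\,\big(\|\gamma^+\|-\theta\|F^-\|\big).
\end{equation}
The linearized equations are $d^+a=\gamma^+$ and $\int a\wedge\beta_j=0$. For $F=da$ the left side of (\ref{pos}) vanishes and $\|F^-\|=\|F^+\|$. Hence $\xi=0$ and $a$ is exact. The index is $-\dim Sp(n)$, so the second claim follows.

For the first claim, take a sequence of solutions of charge zero with $\kappa\to0$ and $\xi\to0$. Then $\|F_A\|\le C|\xi|$. By (\ref{reg}), $\|F_A\|_{L^p}\le C|\xi|$ outside $\hat B_{3/2}$. On an annulus inside $B_3-B_2$ there is a gauge with $\|A\|_{C^1}\le C|\xi|$, by \cite[\S4.4]{dk}. Cutting off there, we get a connection on $X$ that equals $A$ outside $B_3$ and has curvature $O(|\xi|)$ in $L^p$.

A subsequence of these connections converges to a flat one, which is trivial because $\kappa\to0$. So they are represented by small forms $a$ in a slice. In this gauge $u$ is unitary, and $u=1+O(\|a\|)$ in a suitable basis of $E_\infty$. The second equation of (\ref{eq}) gives $\int a\wedge\beta_j=O(\|a\|^2)$. By (F2),
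$$\|a\|\le C\Big(\|da\|_{L^p}+\sum_j\Big|\int a\wedge\beta_j\Big|\Big)\le C|\xi|+C\|a\|^2 ,$$
so $\|a\|\le C|\xi|$. Now use $u$ as the gauge over $X^\circ$. The connection form is still $O(|\xi|)$, and $F_A^+=\gamma^+$. Since $\gamma$ is closed, the left side of (\ref{pos}) is $O(|\xi|^3)$. The right side is at least a positive multiple of $|\xi|^2$. So eventually $\xi=0$ and $a=0$, and $A$ is trivial. \qed

\vspace{.05in}

Fix such an $\eta$, small enough that $\|F_A^+\|^2<1/2$ for all solutions.

\begin{Lem}\label{compact}
Take a sequence of solutions of charge one on $X_{r_i}$. Suppose either that $r_i=r$ is constant, or that $r_i\to r=0$. A subsequence converges modulo gauge, away from a finite set, to a solution on $X_r$. The energy densities converge as measures to that of the limit plus at most one atom. If there is an atom, it has mass $1$ and the limit is trivial. If there is none and $r_i$ is constant, the convergence is in $\Omega^1$ on all of $X_r$.
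\end{Lem}

\proof Pass to a subsequence on which the energy measures converge. Let $Z$ be the finite set of points whose mass exceeds Uhlenbeck's threshold, together with $x_0$ if $r_i\to0$. By (\ref{reg}) and the usual patching of gauges, a subsequence converges in $L^{2p}_{loc}$ away from $Z$. The limit has finite energy and bounded $F^+$. By \cite{u2} and (\ref{reg}) it extends over $Z$, on some bundle.

Sections vanishing near $Z$ are dense in $W^{1,2}$. By Kato's inequality, the eigenvectors of $q_{A_i}$ with bounded eigenvalues are bounded in $L^4$, so none of their $L^2$ mass concentrates on $Z$. By the min-max principle the eigenvalues converge. By elliptic estimates the frames then converge in $W^{1,2p}_{loc}$ away from $Z$. Since $u$ is bounded, and $d_Au$ is bounded in $L^2$, both equations (\ref{eq}) pass to the limit. Moreover $F^+_{A_i}$ converges in $L^p_{loc}$, so (F1) gives convergence in $\Omega^1_{loc}$ away from $Z$.

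As $F^+$ is bounded, the atoms of the energy measure are those of the Chern--Weil measure. Their masses are relative Chern numbers, hence integers. If their total mass is $m$, the limit has charge $1-m\ge-\|F^+\|^2>-1$. So $m\le1$, and if $m=1$ the limit is trivial by Lemma \ref{zero}. \qed

\vspace{.05in}

Embed $X$ topologically in a Euclidean space, and fix a retraction of a neighborhood onto $X$. Let $\nu_A$ be the image under $\pi$ of the probability measure $|F_A|^2/\|F_A\|^2$. We measure the size of $A$ by the smooth function
$$v(A)=\iint|x-x'|^2\,d\nu_A\,d\nu_A .$$
When $v(A)$ is small, retracting the center of mass of $\nu_A$ defines the {\it center} $y(A)\in X$.

A family of gauge classes with stabilizer $\pm1$, parametrized by $P$, carries a universal bundle $\E$ that is defined up to sign. For $n=1$ we define its rational class $c_2(\E)$ to be $-p_1(\ad\E)/4$, and likewise for $E_\infty\to P$. Let $\Delta\in H^4(X\times X)$ be the diagonal class.

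\begin{Lem}\label{small}
If $\eps>0$ is small, and then $r>0$ is small, the solutions of charge one on $X_r$ have the following properties.
\begin{itemize}
\item[(a)] Those with $v\le\eps$ satisfy $\kappa<\eta$ and $|\xi|<\eta$.
\item[(b)] Those with $v=\eps$ form a compact set modulo gauge. Their energy in $\hat B_{2r}$ tends to zero uniformly as $r\to0$.
\item[(c)] Let $n=1$. For a compact family $P$ near those with $v=\eps$, the bundle $\E$ descends to $P\times X$, and
$$c_2(\E)=c_2(E_\infty)+(y\times1)^*\Delta\quad\text{in } H^4(P\times X;\Q).$$
\end{itemize}
\end{Lem}

\proof Along any sequence with $v\to0$ and $r\to0$ there is an atom. By Lemma \ref{compact} the limit is trivial, which proves (a). Conversely, an atom forces $v\to0$. So no atom occurs when $v=\eps$, whether $r$ is fixed or tends to zero. This proves (b).

The conformal structure of the simply connected manifold $\hat B_{2r}$ is independent of $r$. So by (b) the connections are nearly trivial on $\hat B_r$. The frame construction, applied to $\hat B_r$, identifies $\E$ there with a bundle pulled back from $P$. Hence $\E$ descends to $P\times X$.

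Choose a small $\R^4$-bundle neighborhood $T$ of the diagonal in $X\times X$ \cite{ki}. By the proof of (a), the frame $u$ identifies $\E$ with $E_\infty$ over $P\times X^\circ$, outside a fiberwise compact subset of $y^*T$. Over the points of $P$ with $y\notin\bar B_{9/2}$, the fibers of $y^*T$ lie in $X^\circ$. There the resulting relative lift of $c_2(\E)-c_2(E_\infty)$ is a multiple of the Thom class. The multiplicity is the relative Chern number in a fiber. This is the mass of the atom, namely $1$. So the formula holds on $P\times(X-B_5)$. This restriction detects every K\"unneth component except the one in $H^0(P)\otimes H^4(X)$, where both sides equal $1$. \qed

\section{A smooth model of $X$}

The $\overline{\C P}{}^2$ summand was added in order to create one reducible solution.

\begin{Lem}\label{red}
For $\eps$ and then $r$ small, exactly one $Sp(1)$ solution of charge one with $v\le\eps$ has stabilizer larger than $\pm1$. It lies on $L\oplus L^{-1}$, where $c_1(L)$ is dual to $e$. It has $v<\eps$, and it is a nondegenerate solution of the abelian equations.
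\end{Lem}

\proof Such a solution is abelian. Abelian connections satisfy (\ref{reg}) without any smallness assumption, so they cannot concentrate away from $x_0$. By Lemma \ref{compact}, the frame is then unitary on all of $X^\circ$. So it trivializes $L$ there, and since the charge is one, $c_1(L)$ is dual to $\pm e$. Interchanging $L$ and $L^{-1}$ fixes the sign. In this trivialization (\ref{eq}) becomes the linear system
$$F^+=\gamma^+,\qquad \int a\wedge\beta_j=0 .$$
By the linear part of Lemma \ref{zero}, this system has exactly one solution up to gauge, and that solution is nondegenerate.

It remains to see that it solves (\ref{eq}) and has small $v$. We have $\int\langle F\wedge\gamma\rangle=0$ and $\|F^-\|^2=1+\|\gamma^+\|^2$. So (\ref{pos}) bounds $\xi$ and the energy independently of $r$. As $r\to0$, a subsequence of the curvatures converges in $L^p_{loc}(X-x_0)$ to an exact $L^2$ form on $X$ with $F^+=\gamma^+$. This form vanishes by (\ref{pos}). Hence $\xi\to0$ and $v\to0$. Since the periods of $a$ vanish, the connection tends to the trivial one away from $x_0$. Its frame is therefore unitary and close to a constant for small $r$, and it solves (\ref{eq}). \qed

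\vspace{.05in}

Let $V$ be a perturbation of the space of $Sp(1)$ solutions of charge one with $v=\eps$. By Lemmas \ref{small} and \ref{red}, it is a closed oriented smooth manifold of dimension $5-1=4$, possibly disconnected.

\begin{Prop}\label{degree}
The center map $y:V\to X$ has degree $d=\pm1$.
\end{Prop}

\proof Define a size $v'$ and a center $y'\in X_r$ as before, using an embedding of $X_r$ itself. Take $\delta>0$ so small that $v'\le\delta$ implies $v<\eps$, and that the reducible solution has $v'>\delta$. Add to (\ref{eq}) a variable $t\in[0,1]$ and the equation
$$(1-t)(v'-\delta)=t(\eps-v).$$
The zero set consists of the solutions with $v'\ge\delta$ and $v\le\eps$. It is compact by Lemma \ref{compact}.

At the reducible, the abelian part of the problem has index $-1$. So the normal part is a complex linear operator of complex index $3$. Make it surjective by an equivariant perturbation of finite rank. A neighborhood of the reducible is then a cone on $\C P^2$. Remove this cone and perturb the rest. We get a compact oriented $5$-manifold whose boundary consists of $V$, a copy of $\C P^2$, and a manifold $V'$ at $t=0$.

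Consider the class $z=c_2(\E)/[e]$ in its second rational cohomology. It vanishes on $V$, where $\E$ descends to $X$. On $\C P^2$ we have $\ad\E=\R\oplus(L^2\otimes\mathcal O(\pm1))$, so $z$ is an integral generator. On $V'$, for small $\delta$, repeat the last paragraph of the proof of Lemma \ref{small}, with frames defined by a cover of all of $X_r$. It shows that $z$ is the pullback by $y'$ of the class dual to $e$. Since $z^2$ integrates to zero over the boundary, $y':V'\to X_r$ has degree $\pm1$.

Finally, $y$ is defined on the whole cobordism. It is nearly constant on $\C P^2$, and close to $\pi\circ y'$ on $V'$. So it has degree $\pm1$ on $V$. \qed

\begin{Prop}\label{spin}
The bundle $\E$ can be chosen to be a genuine $Sp(1)$ bundle over $V\times X$, and $V$ is spin.
\end{Prop}

\proof One of $X$ and $X\#|E_8|$ becomes smoothable after adding copies of $S^2\times S^2$ \cite[\S\S 8.6, 10.2]{fq}. So there is a degree one map $f:X'\to X$ with $X'$ smooth and spin. The Dirac operator of $X'$ coupled to $f^*E$ is real, and has odd index $-\sigma(X')/4-1$. Hence $-1\in Sp(1)$ acts by $-1$ on its real determinant line. Tensoring $\E$ and $E_\infty$ with this line removes their sign ambiguity. In particular $\ad\E|_{V\times pt}$ and $\fsp(E_\infty)$ are spin bundles over $V$.

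The stable tangent bundle of $V$ is (\ref{tangent}). By Lemma \ref{index}, applied to $\pi:X_r\to X$, it is a quaternionic class plus multiples of these two spin bundles. \qed

\section{The $Sp(2)$ relation}

An $Sp(1)$ configuration on $E$ gives an $Sp(2)$ configuration on $E\oplus\HH$, with trivial second summand. Its adjoint bundle is $\ad E\oplus\R^3\oplus E$. Let $\CL$ be the off-diagonal part of the linearization of (\ref{eq}) on a slice. It commutes with the group $Sp(1)$ of automorphisms of the trivial summand, so it is quaternionic linear. Its index class is $\Ind E+\ell E_\infty$, which has rank zero by (\ref{ch}). Define
$$N=\ch_2(\Ind\E+\ell E_\infty)[V],$$
using the underlying complex bundles. After a generic quaternionic linear perturbation, $\CL$ is invertible outside a finite subset of $V$, where its kernel is a quaternionic line. The signed count of these points is $\pm N$, since the Euler class of a quaternionic line bundle is its second Chern class.

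\begin{Prop}\label{N}
For $\eps$ and then $r$ small, $N=0$.
\end{Prop}

\proof Consider the $Sp(2)$ solutions of charge one with $v=\eps$. They form a compact set by Lemma \ref{small}, and their expected dimension is $(5-3+0)-1=1$.

We first find the reducibles. Suppose a solution has an automorphism other than $\pm1$, and split the bundle into its complex eigenbundles $E_\zeta$. The curvature is small in $L^1(X^\circ)$, because the energy is concentrated near a point. It is small in $L^2(\hat B_{2r})$ by Lemma \ref{small}(b). So each $c_1(E_\zeta)$ is torsion. The charge of $E_\zeta$ is then an integer, and it is at least $-\|F^+\|^2>-1$. These charges add up to $1$, and $E_{\bar\zeta}$ is conjugate to $E_\zeta$. Hence the summand of charge one has $\zeta=\pm1$, and is a quaternionic line bundle. Its complement is a solution of charge zero, which is trivial by Lemma \ref{zero}. So the reducibles are exactly the sums $E\oplus\HH$, where $E$ is an $Sp(1)$ solution with $v=\eps$. By Lemma \ref{red} their stabilizer is $\{\pm1\}\times Sp(1)$.

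A slice at such a point has coordinates $(x,b,\phi)$, corresponding to the three summands of the adjoint bundle. Each coordinate includes its part of $\xi$. Write the equations as $(\Phi_1,\Phi_2,\Phi_3)=0$, and include $v-\eps$ in $\Phi_1$. Modulo the center, the stabilizer is $Sp(1)$. It fixes $x$, and acts on $\phi$ by quaternionic multiplication. So $\{\phi=0\}$ is exactly the locus with noncentral stabilizer. On it $\Phi_3$ vanishes, and $\Phi_2=0$ is the $Sp(1)$ equation for the second summand.

Now blow up this locus. Write $\phi=t\psi$ with $t\ge0$ and $\psi$ in the sphere of directions, and replace $\Phi_3$ by $\Phi_3/t$. This does not depend on the slice. It is the real oriented blow-up of the reducible locus, together with the bundle whose sections are the old sections that are diagonal along the boundary. The group $Sp(1)$ now acts freely. Thus, near the solutions, we obtain a Fredholm section of index $1$ over a Banach manifold with boundary $\{t=0\}$.

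Its zero set is compact. Indeed, when solutions approach a reducible, their unit directions satisfy $\CL\psi\to0$, and so a subsequence of them converges because $\CL$ is Fredholm. The determinant line is oriented in the interior by Section 1, and hence everywhere. A perturbation is therefore a compact oriented $1$-manifold, and the signed count of its boundary points is zero.

We compute this count. At $t=0$ the equation $\Phi_2=0$ has the single nondegenerate solution $b=0$, by Lemma \ref{zero}. Then $\Phi_1=0$ is the equation defining $V$, and the last equation is $\CL_x\psi=0$, with $\psi$ taken up to quaternionic scalars. Perturb the equation for $x$ so as to obtain $V$, and then make $\CL$ generic. The boundary points are exactly the points of $V$ where $\CL$ has a kernel.

It remains to compare signs. On the connections $E\oplus\HH$, the $Sp(2)$ determinant line is the product of the $Sp(1)$ determinant line, a constant line, and the canonically oriented determinant of a quaternionic operator. The space of all connections on $E$ is connected, so our two orientations agree up to one overall sign. Near a boundary point, after the invertible directions are eliminated, the equation is $\Lambda(x)\psi=0$ with $\psi\in\HH$. Here $\Lambda$ is a local diffeomorphism from $V$ to $\HH$. The sign of the point is the local degree of $\Lambda$, up to that overall sign. This is also its contribution to the second Chern number. So the count is $\pm N$. \qed

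\section{Proving $\sigma(X)$ is divisible by $16$}

\proof[Proof of Theorem \ref{main}] Put $c=c_2(\E)\in H^4(V\times X;\Q)$ and $m=c_2(E_\infty)[V]$, and let $\chi=\chi(X)$. The diagonal has self-intersection $\chi$, so Lemma \ref{small}(c) gives
$$c\,[V\times pt]=m+d,\qquad c^2[V\times X]=2m+d\chi .$$
The Chern characters are
$$\ch\E=2-c+\tfrac1{12}c^2,\qquad \ch(\ad\E)_\C=3-4c+\tfrac43c^2 .$$
By (\ref{ch}) and (\ref{tangent}),
\begin{align*}
N&=-\tfrac16(2m+d\chi)+(1+\ell)(m+d)-\ell m,\\
p_1(V)[V]&=-\tfrac83(2m+d\chi)+4(1+\ell)(m+d)-4\ell m .
\end{align*}
The unknown number $m$ cancels in the combination
$$p_1(V)[V]+2N=-3d\chi+6d(1+\ell)=3d\,\sigma(X),$$
which is (\ref{key}). By Propositions \ref{degree} and \ref{N} we get $\sigma(V)=\pm\sigma(X)$. The manifold $V$ is smooth, and it is spin by Proposition \ref{spin}. So $\sigma(V)$ is divisible by $16$, by Rokhlin's theorem. \qed

\section{Proving $h_K$ has no bi-Lipschitz realization}

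\proof[Proof of Corollary \ref{cor}] Part (a) follows because the Kirby--Siebenmann invariant of a closed spin $4$-manifold is $\sigma/8$ modulo $2$ \cite[\S10.2]{fq}.

For (b), cut the universal cover of $M(K)\#H$ along the lifts $\Sigma_i$ of a copy of $\Sigma_K$. The block between $\Sigma_i$ and $\Sigma_{i+1}$ has a unimodular intersection form $L_i$ of signature zero. In the same way, cut the cover of $M_0\#H$ along spheres $S^3_i$. The map $h_K\#\mathrm{id}$ carries blocks to blocks.

Suppose $g$ is a bi-Lipschitz homeomorphism as in the statement. For large $j$, the sphere $S=\tilde g^{-1}(S^3_j)$ lies to the right of $\Sigma_0$. Let $R$ be the compact region between them. The part to the left of $\Sigma_0$ carries $\bigoplus_{i<0}L_i$, and the part to the right of $S$ carries $\bigoplus_{i\ge j}L_i$. So the intersection form of $R$ is $\bigoplus_{0\le i<j}L_i$, and $\sigma(R)=0$.

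The Rokhlin invariant of $\Sigma_K$ is the Arf invariant of $K$. So we can cap off $\Sigma_0$ with a smooth spin manifold of signature $8$ modulo $16$. Cap off $S$ with a ball, using the bi-Lipschitz collar provided by $\tilde g$. The result is a closed Lipschitz spin manifold that contradicts Theorem \ref{main}.

For (c), the two manifolds are homeomorphic because $K3$ splits topologically as the sum of $3(S^2\times S^2)$ and two copies of $-|E_8|$, and one copy can be slid around the orientation reversing loop. Suppose they are bi-Lipschitz homeomorphic, and identify their universal covers. Let $\tau$ be the deck generator that moves points to the right. It reverses orientation. Let $S$ and $S'$ be smooth cross-section spheres for the first and second structures, with $S'$ far to the right, and let $R$ be the region between them. Compute the signature of the region from $S$ to $\tau S'$ by cutting it along $\tau S$, and again by cutting it along $S'$. This gives
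$$\pm16-\sigma(R)=\sigma(R)+0 ,$$
so $\sigma(R)=\pm8$. Capping off $R$ with two balls again contradicts Theorem \ref{main}. \qed

\end{document}
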